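\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Finding Hamilton cycles and perfect matchings\\ in random hypergraphs with few queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Search}{\mathrm{Search}}

\begin{document}
\maketitle

\begin{abstract}
An algorithm explores the random $k$-uniform hypergraph $\mathcal H_k(n,p)$ by asking, one $k$-set at a time, whether it is an edge. We show that for $k\ge3$ and $p\ge(\ln n+\omega(1))/\binom{n-1}{k-1}$ it can find, with high probability, a perfect matching after $(1+o(1))n/k$ positive answers, and a loose Hamilton cycle after $(1+o(1))n/(k-1)$ positive answers. The range of $p$ and the leading terms are best possible, and we determine the second order terms up to a power of $\ln\ln(1/p)$. The argument is self-contained, so it includes a short proof of Kahn's sharp threshold for Shamir's problem.
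\end{abstract}

\section{Introduction}

Spanning structures have been a central topic in the theory of random graphs from its beginning. For hypergraphs the corresponding questions proved much harder. Let $\mathcal H_k(n,p)$ be the $k$-uniform hypergraph on $[n]$ in which every $k$-set is an edge independently with probability $p$. A \emph{perfect matching} consists of $n/k$ disjoint edges. A \emph{loose Hamilton cycle} is a cyclic sequence of $n/(k-1)$ edges covering $[n]$, in which consecutive edges share one vertex and all other pairs are disjoint. We always assume that the relevant ratio is an integer.

The question of when $\mathcal H_k(n,p)$ has a perfect matching with high probability (whp) is known as Shamir's problem. It was open for almost thirty years before Johansson, Kahn and Vu \cite{JKV} found the order of the threshold. In two long papers, Kahn \cite{K1,K2} then showed that isolated vertices are the only obstruction, so that an expected degree of $\ln n+\omega(1)$ suffices. For loose Hamilton cycles the order of the threshold was found in \cite{Fr,DF,DFLS}, and its asymptotic value by Frieze and P\'erez-Gim\'enez \cite{FP}.

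Here we ask how much of the hypergraph must be examined in order to find these structures. Questions of this kind were introduced by Ferber, Krivelevich, Sudakov and Vieira \cite{FKSV}. An \emph{adaptive algorithm} asks queries ``is $e$ an edge?'', each chosen in view of the earlier answers, and it \emph{finds} a structure once all edges of that structure have been answered positively. Computation is free. The number of queries is typically about $1/p$ times the number of positive answers, so we count the latter. The number of edges of the target is an obvious lower bound, and the main theorem of \cite{FKSV} says that for Hamilton cycles in graphs this bound is asymptotically attained as soon as they exist. Later work treated long paths \cite{FKSV2}, fixed subgraphs \cite{CFGH,ABHM,RR}, and a related online model \cite{FKM}.

The proof in \cite{FKSV} relies on rotations of paths, which have no known counterpart for hypergraphs. The existence proofs above are of little help either, since they use the whole hypergraph, with its $\Omega(n\ln n)$ edges. Our main result shows that nevertheless almost no edge has to be wasted. Write $e_0=n/k$ if the target is a perfect matching, and $e_0=n/(k-1)$ if it is a loose Hamilton cycle.

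\begin{theor}\label{thm:main}
Let $k\ge3$ be fixed, and let $p=o(1)$ satisfy $p\ge(\ln n+\omega(1))/\binom{n-1}{k-1}$. For each of the two targets there is an adaptive algorithm which whp finds it in $\mathcal H_k(n,p)$ after at most
\[
e_0+O\Big(p^{-\frac1{k-1}}\big(\ln\ln(1/p)\big)^{\frac k{k-1}}\Big)=(1+o(1))e_0
\]
positive answers.
\end{theor}

The lower bound on $p$ is needed to exclude isolated vertices. The assumption $p=o(1)$ matters only for the second order term, because an algorithm can imitate a smaller density by skipping queries at random. The second order term is nearly optimal.

\begin{theor}\label{thm:lower}
Under the same assumptions there is $c=c(k)>0$ such that every adaptive algorithm whp fails to find the target within $e_0+cp^{-1/(k-1)}$ positive answers.
\end{theor}

To see the difficulty, consider the natural approach for matchings. Choose disjoint edges greedily until $N$ vertices are left, and then query all $k$-sets on these vertices. The leftover has a perfect matching if its degrees are of order $\ln N$, but it then spans about $N\ln N$ edges. This is $o(n)$ only when the expected degree of $\mathcal H_k(n,p)$ is $\omega(\ln^k n)$. Near the threshold, a leftover of size $o(n)$ has isolated vertices.

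We therefore use the leftover only to produce many \emph{almost} perfect matchings, whose sets of uncovered vertices are well spread. Local switches then give each of a small number of other uncovered vertices $\omega(\ln N)$ independent ways to absorb a bounded number of vertices of the leftover, and this is enough to finish. Both steps use the fragmentation method of Alweiss, Lovett, Wu and Zhang \cite{ALWZ} and of Frankston, Kahn, Narayanan and Park \cite{FKNP}, in the form due to Park and Pham \cite{PP}. No existence theorem for either target is used.

\section{Notation}

Implicit constants depend only on $k$. For a finite set $X$, the random subset $X_\rho$ contains each element independently with probability $\rho$. A random set $S$ is \emph{$q$-spread} if $\Pr[T\subseteq S]\le q^{|T|}$ for every set $T$.

We treat both targets together, referring to \emph{case M} (matching) and \emph{case C} (cycle). A \emph{loose path} consists of edges $e_1,\dots,e_t$, $t\ge1$, and distinct specified vertices $x_0,\dots,x_t$, its \emph{joints}. We require that $x_{i-1},x_i\in e_i$, that $e_i\cap e_{i+1}=\{x_i\}$, and that non-consecutive edges are disjoint. The joints $x_0$ and $x_t$ are the \emph{ends}.

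A \emph{partial solution} is a matching in case M, and a collection of vertex-disjoint loose paths in case C. A vertex which it does not cover is \emph{free}. Free vertices and ends are the two \emph{types} of \emph{defects}; in case M there are no ends. The \emph{vector} of a set of defects is $(x,y)$, where $x$ counts the free vertices and $y$ the ends.

The vector of all defects of a partial solution lies in a lattice $\Lambda$. In case M, $\Lambda$ is generated by $(k,0)$. In case C, $y$ is even and $k-1$ divides $x+y/2$, so $\Lambda$ has the basis
\[
\mathbf a=(k-2,2),\qquad \mathbf b=(2k-3,2).
\]
These are the defects created by deleting one edge, or two consecutive edges, from the middle of a path. Note that in case C, $\Lambda$ contains $2(k-1)\mathbb Z^2$.

\section{Auxiliary results}

\subsection{Probabilistic tools}

We use Markov's inequality and the Chernoff bounds, including the following form. If $Z$ is binomial with mean $\mu$ and $0<t\le\mu$, then
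\begin{equation}\label{eq:tail}
\Pr[Z\le t]\le e^{-\mu}(e\mu/t)^t .
\end{equation}

\subsection{Spread families}

The next lemma is what the argument of Park and Pham \cite{PP} gives when stopped after $t$ rounds. We include its proof for completeness.

\begin{lemma}\label{lem:frag}
Let $\mathcal F$ be a family of subsets of $X$ of size at most $\ell$, and suppose that some random member of $\mathcal F$ is $q$-spread. Let $A\ge4$, let $t\ge1$ be an integer with $2^{t-1}\le\ell$, and let $tA^2q\le\rho\le1$. Then with probability at least $1-2(2/A)^{\ell/2^{t-1}}$ some $S\in\mathcal F$ satisfies $|S\setminus X_\rho|\le\ell/2^t$.
\end{lemma}

\begin{proof}
Put $\rho_0=A^2q$, $\ell_i=\ell/2^i$ and $\mathcal F_0=\mathcal F$. We may assume that $X_\rho$ contains independent copies $W_0,\dots,W_{t-1}$ of $X_{\rho_0}$. For $S\in\mathcal F_i$, let its \emph{fragment} be a smallest set of the form $S'\setminus W_i$, where $S'\in\mathcal F_i$ and $S'\subseteq S\cup W_i$. The fragment is a subset of $S$. Let $\mathcal F_{i+1}$ be the set of fragments of size at most $\ell_{i+1}$, and let $\mathcal U_i$ be the set of the other fragments.

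Fix $\mathcal F_i$, and consider a value $W$ of $W_i$ and a set $T\in\mathcal U_i$. The set $Z=W\cup T$ contains a member of $\mathcal F_i$; choose one, $S_Z$, depending only on $Z$. Since $S_Z\setminus W\subseteq T$, minimality gives $T\subseteq S_Z$. Hence each $Z$ arises from at most $2^{\ell_i}$ pairs $(W,T)$. Also $\Pr[W_i=W]\rho_0^{|T|}\le\Pr[W_i=Z]$ and $|T|>\ell_i/2$. Therefore
\[
\mathbb E\sum_{T\in\mathcal U_i}q^{|T|}\le2^{\ell_i}(q/\rho_0)^{\ell_i/2}=(2/A)^{\ell_i}.
\]

If $\mathcal F_t$ is nonempty, the conclusion holds. Otherwise every member of $\mathcal F$ contains a member of some $\mathcal U_i$, and spreadness gives $\sum_i\sum_{T\in\mathcal U_i}q^{|T|}\ge1$. By Markov's inequality this has probability at most $\sum_{i<t}(2/A)^{\ell_i}\le2(2/A)^{\ell_{t-1}}$.
\end{proof}

We also need a partite version. It follows by the replacement argument of McDiarmid \cite{McD}.

\begin{lemma}\label{lem:partite}
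Let $\mathcal F$ be as in Lemma \ref{lem:frag}, with $\ell\ge2$. Suppose that $X$ is partitioned into parts of size $m$, and that every member of $\mathcal F$ has at most one element in each part. Choose $\lambda\le m$ independent uniform elements from each part. If $\lambda/m=\omega(q\ln\ell)$, then whp the chosen elements contain a member of $\mathcal F$.
\end{lemma}

\begin{proof}
Let $\rho=\lambda/(2m)$. By Lemma \ref{lem:frag} with $t=\lfloor\log_2\ell\rfloor+1$ and $A\to\infty$, the set $X_\rho$ whp contains a member of $\mathcal F$. Now replace binomial sampling by $\lambda$ independent samples, one part at a time. Given the outcome in the other parts, either a member is already present, or one appears exactly when a certain subset $R$ of the current part is hit. Since
\[
(1-|R|/m)^\lambda\le e^{-2\rho|R|}\le(1-\rho)^{|R|},
\]
no replacement decreases the probability of success.
\end{proof}

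\subsection{Joining paths into a cycle}

\begin{lemma}\label{lem:cycle}
Let $S$ and $T$ be disjoint sets of equal size. Let $\mathcal P$ be a partition of $S\cup T$ into pairs, of which $\alpha\ge2$ lie inside $S$. There is a $(2e/\alpha)$-spread random perfect matching $\pi$ between $S$ and $T$ such that $\mathcal P\cup\pi$ is always a single cycle.
\end{lemma}

\begin{proof}
Exactly $\alpha$ pairs lie inside $T$ as well. Mark one element in each of these $2\alpha$ pairs, and match the marked elements of $S$ to those of $T$ uniformly at random. Any $v$ given links appear with probability at most $(\alpha-v)!/\alpha!\le(e/\alpha)^v$.

We now have $t\ge\alpha$ paths, each with one endpoint in $S$ and one in $T$. Join them in a uniformly random cyclic order. Given the first step, any $v$ given links appear with probability at most $(t-1-v)!/(t-1)!$ if $v<t$, and at most $1/(t-1)!$ if $v=t$. Both bounds are at most $(2e/t)^v$.
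\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $H\sim\mathcal H_k(n,p)$ and $D=p\binom{n-1}{k-1}$. We assume only that $p=o(1)$ and $D\ge0.99\ln n$, and give an algorithm which whp finds either the target or an isolated vertex, within the stated number of positive answers. This proves the theorem, since the expected number of isolated vertices is at most $ne^{-D}$.

Let $p_1=p/100$, and define $p_2\in[0.99p,p]$ by $1-p=(1-p_1)(1-p_2)$. We may write $H=H_1\cup H_2$ with independent $H_i\sim\mathcal H_k(n,p_i)$, and \emph{test} sets for membership in $H_1$ and $H_2$ separately. Indeed, the algorithm privately labels each $k$-set $e$ by a subset of $\{1,2\}$, distributed as $\{i:e\in H_i\}$ conditioned on being nonempty. It lets $H_i$ consist of the edges whose label contains $i$. To test $e$ in $H_i$, it queries $e$ only if the label contains $i$. It therefore suffices to count positive tests. Below, the \emph{history} means the outcomes of the tests made so far.

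For a sufficiently large constant $C_0$, set
\[
N=\Big\lceil C_0\Big(\frac{\ln\ln(1/p)}p\Big)^{\frac1{k-1}}\Big\rceil,\quad
h=\Big\lfloor\frac N{\ln^2N}\Big\rfloor,\quad
w=\Big\lfloor\frac{\ln N}{100}\Big\rfloor,\quad
\lambda=\lfloor\ln\ln N\rfloor .
\]
Then $N\to\infty$, $N=o(n)$, and
\begin{equation}\label{eq:N}
pN^{k-1}=(1+o(1))\,C_0^{k-1}\ln\ln N .
\end{equation}
Our goal is to use $e_0+O(N\ln\ln N)$ positive tests. Whenever an event is shown to hold whp, we assume it from then on.

\subsection{Outline of the algorithm}

{\bf Phase I:} We greedily build a partial solution with about $N$ free vertices, and cut it into blocks. A switch at a defect removes that defect by breaking $k-1$ blocks, at the price of a bounded number of new defects.

{\bf Phase II:} We reserve four switches at every free vertex. The few vertices for which this fails are covered at once.

{\bf Phase III:} We test all $k$-sets on the remaining free vertices. This gives a large family of partial solutions on them. Their defects are $o(h)$ fixed vertices and a well spread sequence of $\Theta(h)$ variable ones.

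{\bf Phase IV:} We exchange all fixed defects for defects which have $w$ switches each, and adjust their number.

{\bf Phase V:} We connect the defects created by these switches to the variable defects, and finish by Lemma \ref{lem:partite}.

\subsection{Phase I}

We maintain a partial solution $F$, initially empty, and a pool $W$, initially $[n]$. While $|W|>N$ we perform the following step. If no vertex is active, remove one from $W$ and make it active. With $v$ active, test the sets $\{v\}\cup S$, $S\in\binom W{k-1}$, in $H_1$ until an edge is found. Then $v$ ceases to be active. If an edge was found, add it to $F$ and remove $S$ from $W$; in case C, also make a vertex of $S$ active, as the next joint of the current path. Otherwise the step \emph{fails}.

Let $U$ be the set of free vertices at the end.

\begin{claim}
Whp $|U|=N+o(h)$, and in case C the number of paths in $F$ is $o(h)$.
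\end{claim}

\begin{proof}
No set is tested twice, and different steps use pools of different sizes, all at least $N$. By \eqref{eq:N}, the expected number of failed steps is at most
\[
\sum_{i\ge N}e^{-p_1\binom i{k-1}}\le\sum_{i\ge N}e^{-5(i/N)\ln\ln N}\le\frac N{\ln^5N}.
\]
A failed step leaves one free vertex or terminates one path, and the final pool has $N-O(1)$ vertices. The claim follows from Markov's inequality.
\end{proof}

In case M, the \emph{blocks} are the edges of $F$, and all their vertices are called \emph{inner}. In case C, we remove from consideration the first and last edge of each path, and take along the rest as many subpaths with $1000k$ edges as possible, separated by single edges. These subpaths are the blocks, and all vertices of a block except its two extreme joints are inner. In both cases the blocks are vertex-disjoint, and there are at least $(1-\frac1{500k}-o(1))n$ inner vertices. Initially all blocks are \emph{unused}.

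The routine $\Search(v,t)$ tests in $H_2$, one by one, the sets consisting of $v$ and $k-1$ inner vertices from distinct unused blocks. Each edge it finds is called a \emph{switch} at $v$, and the $k-1$ blocks of this switch are immediately marked used. The routine stops after finding $t$ switches, and it \emph{fails} if it runs out of sets before that.

We run the routine at most once at each vertex, only at vertices outside the unused blocks, and always with $t\le0.01\ln n$. Only $O(N)$ blocks will ever be marked used.

\begin{claim}\label{cl:search}
Conditionally on the history, a search fails with probability at most $n^{-0.9}$. If $D>10\ln n$, it fails with probability at most $n^{-2}$.
\end{claim}

\begin{proof}
Every set tested in $H_2$ during Phases II--IV contains a vertex at which a search has already been started. Hence none of the sets available to a new search has been tested in $H_2$ before. A failed search has tested at least
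\[
\Big(1-\frac1{500k}-o(1)\Big)^{k-1}\binom{n-1}{k-1}\ge0.99\binom{n-1}{k-1}
\]
sets. Its probability is thus at most $\Pr[Z\le0.01\ln n]$, where $Z$ is binomial with mean at least $0.99^2D\ge0.97\ln n$. Both bounds follow from \eqref{eq:tail}.
\end{proof}

To \emph{apply} a switch $e$ at a defect $v$, we delete all edges of its blocks and add $e$. In case C, if $v$ is an end then $e$ extends its path, and another vertex of $e$ becomes the end. If $v$ is free then $e$ forms a path by itself, with ends in $e\setminus\{v\}$. These ends are chosen by a fixed rule.

The result is a partial solution in which $v$ is no longer a defect. The new defects lie in the blocks of $e$, and we call them its \emph{children}. We apply a switch only when all edges from Phase I which meet its blocks are still present. So the number of its children of each type depends only on the type of $v$.

\subsection{Phase II}

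Run $\Search(u,4)$ for every $u\in U$, and let $B$ be the set of vertices at which it fails. By Claim \ref{cl:search}, whp $|B|\le n^{0.2}$, and $B=\emptyset$ if $D>10\ln n$. If $D\le10\ln n$ then $N\ge n/\ln n$, so $|B|=o(h)$ in either case.

For each $u\in B$ we choose an edge $e_u\ni u$ of $H$. If $u$ has a switch, we take one. Otherwise we test the sets containing $u$ in both $H_1$ and $H_2$ until we find an edge, which we call \emph{new}. If there is none, then $u$ is isolated and we stop.

Delete from $F$ all edges which meet some $e_u$. Call a block \emph{spoiled} if it meets a deleted edge, and mark the spoiled blocks used.

\begin{claim}\label{cl:low}
Whp the edges $e_u$, $u\in B$, are pairwise disjoint, and every vertex of $U\setminus B$ has two switches with no spoiled block.
\end{claim}

\begin{proof}
We may assume that $D\le10\ln n$. Condition on the history up to the end of the searches. The \emph{territory} of $u\in U$ consists of $u$ and the vertices of all edges from Phase I which meet a block of one of its switches. Call two vertices \emph{close} if they are equal or lie in a common territory. Each vertex is close to $O(1)$ vertices.

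The sets not yet found to be edges belong to $H$ independently, with probabilities at most $p$. Consider those among them which are edges through $B$. The expected number of such edges $e\ni u\in B$ in which a vertex of $e\setminus\{u\}$ is close to a vertex of $B$, or to another vertex of $e\setminus\{u\}$, is $O(|B|^2n^{k-2}p)$. The expected number of pairs of distinct such edges $e\ni u$, $e'\ni u'$, with $u,u'\in B$, in which a vertex of $e\setminus\{u\}$ is close to a vertex of $e'\setminus\{u'\}$, is $O(|B|^2n^{2k-3}p^2)$. Both quantities are $O(|B|^2D^2/n)=o(1)$, so whp neither configuration occurs. Switches at different vertices of $U$ are disjoint and lie in the respective territories. Hence the edges $e_u$ are disjoint.

If $e_u$ is a switch, it spoils only its own blocks. So a block of $u'\in U\setminus B$ can be spoiled only by a vertex of a new edge lying in the territory of $u'$. There is at most one such vertex, and the edges from Phase I through it meet at most two blocks. Thus at most two of the four switches at $u'$ are affected.
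\end{proof}

Add the edges $e_u$ to $F$. In case C, each forms a path by itself, with ends in $e_u\setminus\{u\}$; this is possible as $k\ge3$. Now no vertex of $B$ is a defect.

Let $K\subseteq U$ be a largest set of free vertices whose size is divisible by $k(k-1)$. Then $|K|=N+o(h)$, and $F$ has $o(h)$ defects outside $K$.

\subsection{Phase III}

We first describe which defects will be needed inside $K$. A \emph{team} is a set of defects outside $K$ with vector $\mathbf t$, where $\mathbf t=(k,0)$ in case M and $\mathbf t=2(k-1)(\mathbf a+\mathbf b)$ in case C. Applying one switch at each member of a team produces a constant number $s$ of children. We list them with the ends first, so that the sequence of their types is always the same.

In Phase V, each child will form an edge with $k-1$ vertices of $K$. Accordingly, put $r=(k-1)s$, and let $\Omega\subseteq K^r$ be the set of sequences made of $s$ groups, each consisting of $k-1$ distinct vertices. The groups correspond to the children.

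We give a type to each of the $r$ positions. In case C, the first position of a group is an \emph{end position} if its child is an end, and the first two are end positions if its child is free. All other positions, and all positions in case M, are \emph{free positions}. The vector $\mathbf r$ counting the positions of the two types lies in $\Lambda$. Indeed, it is an integer linear function of $\mathbf t$, so it is divisible by $k$ in case M and by $2(k-1)$ in case C.

In this phase we test all $k$-subsets of $K$ in $H_2$. By \eqref{eq:N}, whp $O(N\ln\ln N)$ tests are positive.

\begin{claim}\label{cl:reservoir}
Whp there are a set $I$ of size $(1-o(1))h$, a nonempty family $\mathcal Y\subseteq\Omega^I$, and a set $E\subseteq K$ of $o(h)$ vertices with assigned types, such that the following hold.
\begin{enumerate}[$(i)$]
\item For every $Y\in\mathcal Y$ the entries of $Y$ are distinct and lie outside $E$. Moreover, $H_2[K]$ contains a partial solution $F_Y$ whose defects in $K$ are exactly the vertices of $E$, with their assigned types, and the entries of $Y$, with the types of their positions.
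\item A uniformly random $Y\in\mathcal Y$ has prescribed entries in $a$ given positions with probability at most $(3/|K|)^a$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $Y\in\Omega^h$ with distinct entries. We define a random partial solution on $K$, in the complete hypergraph, whose defects in $K$ are the entries of $Y$.

In case M, take a uniformly random perfect matching on the other vertices of $K$. In case C, pair up the entries in end positions, and fix a template of paths of nearly equal lengths joining these pairs. Then assign the vertices of $K$ not in $Y$ to the remaining places of the template by a uniformly random bijection. The divisibility conditions hold because $\mathbf r\in\Lambda$ and $k(k-1)$ divides $|K|$. Each path has $\Theta(\ln^2N)$ edges.

This random set of edges is $O(N^{1-k})$-spread. To see this, consider a set $J$ of edges which can occur together. In either case, a given assignment of $v$ vertices to places has probability at most $(3/N)^v$. A component of $J$ with $i$ edges has $(k-1)i+1$ vertices. If it contains no entry of $Y$, it can be placed in at most $2N(k!)^i$ ways. If it contains an entry of $Y$, it can be placed in at most $(k!)^i$ ways. If it contains two entries, it is an entire path, so that $N\le2^i$. In all three situations it contributes a factor of at most $(O(N^{1-k}))^i$.

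Apply Lemma \ref{lem:frag} with $\ell=N$, $A=4$, $t=\lceil4\log_2\ln N\rceil$ and $\rho=p_2$. Its hypothesis holds by \eqref{eq:N}. We find that whp all but $N/\ln^4N$ edges of one of these partial solutions belong to $H_2$. By Markov's inequality, whp this is true for at least half of the sequences $Y$ with distinct entries. Since $h=o(N)$, these sequences have density $e^{-o(h)}$ in $\Omega^h$.

For each such $Y=(Y_1,\dots,Y_h)$, delete the edges missing from $H_2$. Let $T_0$ be the set of indices $i$ for which $Y_i$ has an entry in a deleted edge. The defects in $K$ are now the entries of $Y_i$ for $i\notin T_0$, with the correct types, and a set $E_0$ of further vertices. Both $T_0$ and $E_0$ have size $O(N/\ln^4N)$, so there are $e^{o(h)}$ possibilities for $T_0$, $E_0$ and the types on $E_0$. Keep the most frequent possibility and discard the coordinates in $T_0$. This gives a family of density $e^{-o(h)}$ in $\Omega^{[h]\setminus T_0}$.

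We now pass to a spread subfamily, as in \cite{ALWZ}. For $T\subseteq[h]\setminus T_0$ and $y\in\Omega^T$, let $d(T,y)$ be the density of the family among the sequences which agree with $y$ on $T$. Choose $T$ and $y$ maximizing $2^{-|T|}d(T,y)$. Comparison with $T=\emptyset$ shows that $|T|=o(h)$. Let $I=[h]\setminus(T_0\cup T)$, let $\mathcal Y\subseteq\Omega^I$ be the set of extensions of $y$ in the family, and let $E$ consist of $E_0$ and the entries of $y$. Then $(i)$ holds.

By maximality, any $j$ coordinates of a uniform $Y\in\mathcal Y$ take given values with probability at most $(2/|\Omega|)^j$. Any $a$ positions lie in at most $a$ coordinates. Summing over the other entries of these coordinates bounds the probability in $(ii)$ by $2^a(|K|-k)^{-a}\le(3/|K|)^a$.
\end{proof}

\subsection{Phase IV}

For every $Y\in\mathcal Y$, the union $F\cup F_Y$ is a partial solution. Apart from the entries of $Y$, it has $o(h)$ defects, and neither these nor their types depend on $Y$. We call them \emph{fixed}. All changes made in this phase are likewise independent of $Y$.

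A \emph{terminal} is a defect $v\notin U$ at which $\Search(v,w)$ has succeeded. We replace the fixed defects by terminals as follows.

\begin{enumerate}[(a)]
\item If $v\in U$, then $v\notin B$, so Claim \ref{cl:low} provides two switches at $v$ with no spoiled block. Run $\Search(\cdot,w)$ at all their children, and apply a switch for which all these searches succeed.
\item If $v\notin U$ lies in an edge deleted in Phase II, run $\Search(v,w)$.
\item Otherwise $v$ is an end from Phase I, and its edge $e$ lies in no block. Run $\Search(v,w)$. If it fails, choose a vertex of $e$ which is not a joint, make it the end in place of $v$, and run the search there.
\end{enumerate}

\begin{claim}
Whp all fixed defects are now terminals.
\end{claim}

\begin{proof}
We use Claim \ref{cl:search}. There are $O(n^{0.2})$ searches in (b), so whp all succeed. In (a) we can get stuck only if two of the $O(1)$ searches made for $v$ fail. In (c) we can get stuck only if two searches fail within the same edge. The probability that either ever happens is $O(n\cdot n^{-1.8})=o(1)$.
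\end{proof}

Let $\mathbf z$ be the vector of the terminals. Its entries are $o(h)$. Since $\mathbf z+|I|\mathbf r\in\Lambda$, we have $\mathbf z\in\Lambda$. Hence $|I|\mathbf t-\mathbf z$ is a combination of the basis vectors of $\Lambda$ with positive integer coefficients of order $h$.

Each basis vector can be realized by deleting one edge, or two consecutive edges, from an unused block. For each basis vector, select twice as many unused blocks as its coefficient and mark them used. Run $\Search(\cdot,w)$ at all defects which the deletions would create. By Claim \ref{cl:search} and Markov's inequality, whp all searches succeed in at least half of these blocks. Carry out the required number of deletions in such blocks.

The terminals now have vector exactly $|I|\mathbf t$. Partition them into teams indexed by $I$. This phase ran $O(h)$ searches, with $O(hw)=o(N)$ positive tests.

\subsection{Phase V}

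For $i\in I$ and $j\in[w]$, the \emph{option} $(i,j)$ consists of the $j$-th switch of every member of team $i$. It has $s$ children, and different options have disjoint sets of blocks.

For each child $y$ of each option, test the sets $\{y\}\cup P$, $P\in\binom K{k-1}$, in $H_2$, in a uniformly random order, until $\lambda$ edges are found. None of these sets was tested in $H_2$ before. Indeed, they avoid $B$, they do not lie inside $K$, and they contain $k-1\ge2$ vertices of $U$, whereas a set tested by a search contains at most one. Call an option \emph{good} if $\lambda$ edges are found for all its children.

By \eqref{eq:N}, the options are good independently, each with probability $1-o(1)$. A given team has fewer than $w/2$ good options with probability at most $2^w(o(1))^{w/2}=o(1/N)$. So whp every team has at least $w/2$ good options. Condition on the set $\mathcal O$ of good options.

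For a child of a good option, the sets $P$ found form a uniformly random $\lambda$-subset of $\binom K{k-1}$. We can therefore couple them with $\lambda$ independent uniform sequences of $k-1$ distinct vertices of $K$, each of which is an ordering of one of the sets found. Concatenating these sequences over the $s$ children gives $\lambda$ independent uniform elements of $\Omega$ for each good option. We regard them as samples from the corresponding part of $X=\mathcal O\times\Omega$.

\begin{claim}\label{cl:final}
There is an $O\big(\frac1{w|\Omega|}\big)$-spread random set $S\subseteq X$, with one element for each team and with distribution independent of the samples, which has the following property. If all elements of some possible value of $S$ have been sampled, then the edges found contain the target.
\end{claim}

\begin{proof}
Choose $Y\in\mathcal Y$ uniformly, and independently choose a uniform good option $(i,j_i)$ for every $i\in I$. Apply the switches of these options to the partial solution corresponding to $Y$. Its defects become the entries of $Y$ and the children of the chosen options.

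In case M, put $Y'=Y$. Adding, for each child, the set formed by it and its group in $Y'$ gives a perfect matching.

In case C, we first permute the entries in the end positions. Let $M\le r|I|$ be the number of these positions. Apply Lemma \ref{lem:cycle} to the set of end positions and the set of entries occupying them, with the following pairs. A free child pairs the two end positions of its group. A path pairs its two ends, where an end which is a child is represented by the end position of its group. Each team has a free child, so $\alpha\ge|I|\ge M/r$. Let $Y'$ be obtained from $Y$ by reassigning the entries to the end positions according to $\pi$. Adding, for each child, the set formed by it and its group in $Y'$ covers every free vertex once. As $\mathcal P\cup\pi$ is a single cycle, it joins the paths into a loose Hamilton cycle.

Let $S=\{((i,j_i),Y'_i):i\in I\}$. If its elements have been sampled, all the added sets are edges which have been found.

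It remains to check spreadness. Prescribe the elements of $S$ for $u$ teams. The prescribed options are chosen with probability at most $(2/w)^u$. Let $v\le ru$ be the number of end positions of these teams. There are at most $M^v$ ways to specify the positions of $Y$ from which their entries come. For each of them, $Y$ must have prescribed entries in $ru$ given positions, which has probability at most $(3/|K|)^{ru}$ by Claim \ref{cl:reservoir}. Given $Y$ and the options, $\pi$ makes the required assignments with probability at most $(2er/M)^v$. (In case M these two factors involving $v$ are absent.) Since $|\Omega|\le|K|^r$, the total probability is at most
\[
\Big(\frac2w\Big)^u\Big(\frac{6er}{|K|}\Big)^{ru}\le\Big(\frac{2(6er)^r}{w|\Omega|}\Big)^u. \qedhere
\]
\end{proof}

Since $\lambda w=\omega(\ln N)$, Lemma \ref{lem:partite} applies to the possible values of $S$, with $m=|\Omega|$ and $\ell=|I|$. Hence whp the edges found contain the target.

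Finally, Phase I has at most $e_0$ positive tests, Phase II has $O(N)$, and Phase III has $O(N\ln\ln N)$. Phases IV and V have $O(hw\lambda)=o(N)$. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:lower}}

As in the lower bound of \cite{FKSV}, we use the fact that shortly before the end only a few vertices can lie in a useful edge. Let $t=\lfloor c'p^{-1/(k-1)}\rfloor$, where $c'>0$ is so small that $(7kt)^kp\le t/4$, and let $\sigma=t/(8k)$. Note that $t\to\infty$ and $t=o(n)$.

Let $F$ consist of the first $e_0-t$ edges found by the algorithm. Let $Z$ be the set of vertices not covered by $F$. In case C, add to $Z$ the vertices of every edge of $F$ which has at most one vertex of degree at least two in $F$.

Suppose that the algorithm finds a copy $T$ of the target within $e_0+\sigma$ positive answers. Then $|F\setminus T|\le\sigma$ and $t\le|T\setminus F|\le t+\sigma$. Every vertex of $Z$ lies in an edge of $F\setminus T$, in an edge of $T\setminus F$, or in a neighbour in $T$ of the latter. So $|Z|\le7kt$.

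Conversely, an edge of $T\setminus F$ lies inside $Z$ unless it, or one of its neighbours in $T$, meets an edge of $F\setminus T$. This excludes at most $4k\sigma=t/2$ edges. Thus $Z$ spans at least $t/2$ edges of $H$ outside $F$.

However, $Z$ is determined at the moment when $F$ is complete. Given the answers up to that moment, if $|Z|\le7kt$ then the number of edges of $H[Z]$ outside $F$ is stochastically dominated by $\Bin((7kt)^k,p)$. This is whp less than $t/2$, which proves the theorem. \qed

\section{Concluding remarks}

We have shown that the obvious lower bound on the number of queries is asymptotically attained for perfect matchings and loose Hamilton cycles in random hypergraphs, whenever these whp exist. The proof also covers the critical window. If $D=\ln n+x$ with $x$ fixed, the number of isolated vertices is asymptotically Poisson with mean $e^{-x}$, so the algorithm finds the target with probability tending to $e^{-e^{-x}}$.

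Theorems \ref{thm:main} and \ref{thm:lower} leave a gap of a power of $\ln\ln(1/p)$ in the second order term, which we have not closed. We expect the lower bound to be correct. Our algorithm also uses exhaustive search in Phases III and V, and says nothing about polynomial running time.

Another question raised in \cite{FKSV} concerns finding a fixed graph $\Gamma$. Following \cite{CFGH}, let $f(\Gamma,p)$ be the number of queries needed to find $\Gamma$ with probability $1/2$ in the infinite random graph of density $p\to0$. Its order was recently determined for cliques \cite{RR}, and a $2$-degenerate graph with $f(\Gamma,p)=p^{-2+o(1)}$ was given in \cite{ABHM}. We do not settle the general problem, but below the exponent $2$ it has a simple answer.

Let $j(\Gamma)$ be the least $j$ such that $V(\Gamma)$ has an ordered partition into sets inducing trees on at most $j$ vertices, in which every vertex has at most one neighbour in the earlier sets. Put $j(\Gamma)=\infty$ if there is no such partition.

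\begin{proposition}
Let $\Gamma$ be a fixed graph containing a cycle. If $j=j(\Gamma)$ is finite, then $f(\Gamma,p)=\Theta_\Gamma(p^{-2+1/j})$. Otherwise $f(\Gamma,p)\ge p^{-2+o(1)}$.
\end{proposition}

\begin{proof}
For the upper bound, embed the trees in order. For each vertex of the current tree, collect $Cp^{-1+1/j}$ fresh candidates, adjacent to the image of its earlier neighbour if it has one. Then query all pairs of candidates. This takes $O(p^{-2+1/j})$ queries. By the second moment method, for large $C$ the tree appears with probability close to $1$.

For the lower bound, fix $j\ge2$ and allow $\varepsilon p^{-2+1/j}$ queries, with $\varepsilon$ small. Whp the edges found cover at most $b=\lceil4\varepsilon p^{-1+1/j}\rceil$ vertices. Call an edge \emph{late} if both its endpoints were covered before it was queried. Numbering the vertices in the order in which they are covered, we can couple the late edges with a subgraph of $\mathcal G(b,p)$. So with probability at least $0.9$ they form a forest whose components have fewer than $j$ vertices. Stop the algorithm if this property, or the bound $b$, is violated.

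Orient every other edge away from an endpoint which it covers for the first time. Each vertex then has at most one outgoing arc. Call a path or cycle \emph{forward} if it follows arcs in their direction and late edges in either direction. The set of pairs joined by a forward path with fewer than $|V(\Gamma)|$ edges only grows, and it has size $O_{\Gamma,j}(b)$. Since $bp=o(1)$, whp no query at such a pair is positive. Hence there is no forward cycle of length at most $|V(\Gamma)|$.

Now suppose that a copy of $\Gamma$ is found. The components formed by its late edges are induced trees, and they can be ordered so that all arcs point to earlier components. Therefore $j(\Gamma)<j$. This proves both lower bounds.
\end{proof}

Every $2$-degenerate graph can be found greedily with $O(p^{-2})$ queries, so the proposition determines the exponent of $f(\Gamma,p)$ for all such graphs containing a cycle.

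\end{document}
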